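\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Or}{\mathsf O}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\piorb}{\pi_1^{\mathrm{orb}}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inn}{inn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
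\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Realizing limits of collapse with bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize, up to arbitrarily small bi-Lipschitz distortion, the compact
metric spaces that are Gromov--Hausdorff limits of closed manifolds of some
fixed dimension with uniformly bounded sectional curvature. For Riemannian
orbifolds the characterization is exact: an orbifold is such a limit if and
only if a twisted cohomology class of degree two detects all its local groups.
We make this criterion explicit in dimensions at most three, and show that it
is undecidable in every higher dimension.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem in the convergence theory of Riemannian manifolds is to say
which metric spaces occur as limits under a given curvature bound. By a
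theorem of Gromov~\cite{Gromov}, the class $\mathcal M(n,D)$ of closed
$n$-manifolds with $|\sec|\le1$ and diameter at most $D$ is precompact in the
Gromov--Hausdorff topology. The problem of determining its closure is the
starting point of Fukaya's paper~\cite[\S0]{Fuk88}. We study this problem
without prescribing the dimension or the scale. Accordingly, a compact metric
space is called a \emph{limit space} if it is the Gromov--Hausdorff limit of
closed connected $n$-manifolds with $|\sec|\le K$, for some $n$ and $K$.

Much is known about necessary conditions. Fukaya~\cite{Fuk88} proved that every
limit space is the orbit space of an isometric action of a compact Lie group
whose isotropy groups are finite extensions of tori, see also Cheeger, Fukaya,
and Gromov~\cite{CFG}. Naber and Tian~\cite{NT} showed that it is an orbifold
away from a set of codimension at least three. These conclusions are satisfied
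by every closed Riemannian orbifold. In the other direction, Cheeger and
Gromov~\cite{CG} collapsed any manifold with a pure polarized $F$-structure,
Fukaya~\cite{Fuk89} studied which bundles over a smooth manifold collapse to
their base, and Bettiol, Derdzinski, and Piccione~\cite{BDP} proved that every
closed flat orbifold is a limit of flat manifolds. To our knowledge, no
condition that is both necessary and sufficient was available, even for
orbifolds.

The missing condition is global. Let a compact Lie group $G$ act smoothly on a
closed manifold $Y$, with connected orbit space, and let $Y_G=EG\times_GY$ be
the Borel construction. Each subgroup $C$ of an isotropy group $G_y$ gives a
map $BC\to Y_G$. We call the action \emph{special} if there are a local system
$L$ of finitely generated free abelian groups on $Y_G$ and a class in
$H^2(Y_G;L)$ whose pullback to $BC$ is nonzero for every such $C$ of prime
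order. Our first result is a converse to Fukaya's theorem:

\begin{mainthm}\label{thm:A}
Limit spaces are the orbit spaces of special actions, in the following sense.
\begin{enumerate}[\rm(a)]
\item The orbit space of a special isometric action on a closed Riemannian
manifold is a limit space. The approximating manifolds can be chosen to have a
common finite Riemannian covering.
\item Every limit space is isometric to the orbit space of a special action,
with respect to a continuous invariant Riemannian metric. In particular, for
every $\varepsilon>0$ it is $(1+\varepsilon)$-bi-Lipschitz to a space as
in~{\rm(a)}.
\end{enumerate}
\end{mainthm}

If $Y$ is a point and $G$ is finite, classes of this kind are the ones that
define torsion-free extensions of $G$ by a lattice, and we borrow the word
``special'' from the theory of Bieberbach groups~\cite{Charlap}. They play the
same role in the theory of Seifert fiberings~\cite{LR}. The main difficulty in
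Theorem~\ref{thm:A} is that collapse produces bundles with infranil fibers,
whereas a class in $H^2$ describes a bundle of tori. We show that the former
can always be traded for the latter, at the cost of raising the dimension.
Thus, up to the distortion in~(b), nilpotent collapse gives no more limit
spaces than collapse along tori.

The same space may be an orbit space in many ways. For orbifolds, it is enough
to test one of them. We call an $m$-dimensional orbifold \emph{special} if the
$\Or(m)$-action on its frame bundle is special. Orbifolds are allowed to have
mirror strata.

\begin{mainthm}\label{thm:B}
A closed Riemannian orbifold is a limit space if and only if it is special. In
particular, this property does not depend on the metric, and it passes to and
from finite coverings.
\end{mainthm}

\begin{maincor}\label{cor:C}
A closed Riemannian orbifold with finite orbifold fundamental group is a limit
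space if and only if its universal covering is the quotient of a closed
manifold by an almost free torus action.
\end{maincor}

For instance, the positively curved $4$-orbifold $S^7/\SU(2)$ given by the
irreducible representation on $\C^4$ is not a limit space, although its only
nontrivial local group is $\Z_3$ (Example~\ref{ex:S7}). In contrast, every
closed orbifold is a limit of manifolds with a \emph{lower} curvature bound,
as one sees by shrinking the fibers of its frame bundle. Unlike the
restrictions found by Kapovitch~\cite{Kap} in that setting, our obstruction
cannot be seen locally. Indeed, every point of an orbifold has a neighborhood
isometric to an open subset of a finite quotient of a closed manifold, and
such quotients are limit spaces.

In low dimensions, the criterion can be made completely explicit:

\begin{mainthm}\label{thm:D}
Every closed Riemannian orbifold of dimension at most $2$ is a limit space. A
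closed Riemannian $3$-orbifold is a limit space if and only if all local groups
of its universal covering are abelian, and there are $3$-orbifolds for which
this fails.
\end{mainthm}

No such classification is possible in higher dimensions. Recall that an
orbifold is \emph{good} if it is covered by a manifold.

\begin{mainthm}\label{thm:E}
Let $m\ge4$. There is no algorithm that decides whether a closed orientable
$m$-orbifold is a limit space. Moreover, there are good closed $m$-orbifolds
that are not limit spaces.
\end{mainthm}

Two finer questions are not answered here. We do not determine the least
dimension of manifolds that converge to a given limit space, nor exactly which
nonsmooth metrics occur in Theorem~\ref{thm:A}(b).

Section~\ref{sec:prelim} contains the first properties of special classes and
the results on collapse and group actions that we use. The passage from
infranil bundles to torus bundles is carried out in Section~\ref{sec:bundles},
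and Theorems~\ref{thm:A} and~\ref{thm:B} are proved in
Section~\ref{sec:sequences}. Section~\ref{sec:examples} gives examples,
including the proofs of Corollary~\ref{cor:C} and Theorem~\ref{thm:E}, and
Section~\ref{sec:low} proves Theorem~\ref{thm:D}. A lemma on homeomorphisms of
orbifolds is deferred to Appendix~\ref{app}.

\section{Orbit spaces and special classes}\label{sec:prelim}

In this section, we fix notation and collect the facts needed later.

\subsection{Actions and orbifolds}
Throughout, $G$ is a compact Lie group and $C$ is a group of prime order. A
\emph{$G$-manifold} is a closed, possibly disconnected, manifold $Y$ with a
smooth $G$-action such that $Y/G$ is connected. Then $Y_G$ is connected. For
$y\in Y$ and $C\subset G_y$, let
\[
\iota_{y,C}\colon BC=EG/C\longrightarrow Y_G,\qquad [e]\longmapsto[e,y].
\]

Orbifolds are smooth, effective, and connected. The orthonormal frame bundle
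$\Fr(\cO)$ of a closed Riemannian $m$-orbifold $\cO$ is a Riemannian
$\Or(m)$-manifold. Its orbit space is isometric to $\cO$, and its isotropy
groups are the local groups $\Gamma_x$. The Borel construction
$B\cO=\Fr(\cO)_{\Or(m)}$ is a model for the classifying space of the groupoid
of germs of changes of charts~\cite{Haefliger}, and
$\pi_1(B\cO)=\piorb(\cO)$. The local groups of the universal covering are the
kernels of the maps $\Gamma_x\to\piorb(\cO)$. See~\cite{BH,Thurston} for
background.

\subsection{Special classes}
A \emph{lattice} on a space $B$ is a local system $L$ of finitely generated
free abelian groups. A class $\alpha\in H^2(B;L)$ \emph{detects} a map
$f\colon BC\to B$ if $f^*\alpha\ne0$. Finitely many classes can be combined
into a single class, with coefficients in the direct sum of their lattices,
which detects every map that one of them detects.

\begin{definition}
A class in $H^2(Y_G;L)$, where $L$ is a lattice, is \emph{special} if it
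detects all the maps $\iota_{y,C}$. A $G$-manifold is \emph{special} if it has
a special class, and a closed orbifold $\cO$ is \emph{special} if $\Fr(\cO)$
is.
\end{definition}

The second half of the following proof is the cohomological form of the theorem
of Auslander and Kuranishi~\cite{AK} that every finite group acts freely on a
torus. That theorem is used in the same way in \cite[\S3]{BDP} to resolve flat
orbifolds.

\begin{lemma}\label{lem:cover}
Let $q\colon B'\to B$ be a finite covering of a connected CW complex, let $L'$
be a lattice on $B'$, and let $\alpha'\in H^2(B';L')$. There are a lattice $L$
on $B$ and a class $\alpha\in H^2(B;L)$ detecting every map $BC\to B$ that
either has a lift to $B'$ detected by $\alpha'$, or has no lift to $B'$.
\end{lemma}

\begin{proof}
By Shapiro's Lemma, there is $\alpha_1\in H^2(B;q_*L')$ such that the
evaluation map $q^*q_*L'\to L'$ sends $q^*\alpha_1$ to $\alpha'$. Thus
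$\alpha_1$ detects the maps of the first kind.

Let $\Phi$ be the finite monodromy group of $q$. For each subgroup
$C\subset\Phi$ of prime order, apply the previous paragraph to the covering
$BC\to B\Phi$ and a generator of $H^2(BC;\Z)$. Combining the results gives a
class on $B\Phi$ with nonzero restriction to all these subgroups. Let
$\alpha_2$ be its pullback to $B$. If $f\colon BC\to B$ has no lift, then the
induced homomorphism $C\to\Phi$ is injective, so $\alpha_2$ detects $f$. Take
$\alpha=(\alpha_1,\alpha_2)$.
\end{proof}

\begin{corollary}\label{cor:cover}
If $\cO'\to\cO$ is a finite covering of closed orbifolds, then $\cO$ is
special if and only if $\cO'$ is. In particular, orbifolds that are finitely
covered by closed manifolds are special.
\end{corollary}

\begin{proof}
Special classes pull back to special classes. Conversely, the lifts of
$\iota_{y,C}$ to $B\cO'$ are the maps $\iota_{y',C}$, where $y'\in\Fr(\cO')$
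lies over $y$ and is fixed by $C$. So Lemma~\ref{lem:cover} applies.
\end{proof}

\begin{lemma}\label{lem:abelian}
Let $\cO$ be special, and suppose that a subgroup $\Gamma\subset\Gamma_x$ has
trivial image in every finite quotient of $\piorb(\cO)$. Then $\Gamma$ is
abelian.
\end{lemma}

\begin{proof}
Let $\alpha\in H^2(B\cO;L)$ be special, where $L$ has rank $k$. Since
$\GL(k,\Z)$ is residually finite, $\Gamma$ acts trivially on $L$. The pullback
of $\alpha$ to $B\Gamma$ therefore lies in
$H^2(\Gamma;\Z^k)=\Hom(\Gamma,\R^k/\Z^k)$. This homomorphism is nontrivial on
every subgroup of prime order, hence injective.
\end{proof}

\subsection{Collapse and resolution}
An \emph{infranilmanifold} is a closed manifold $N/\Lambda$, where $N$ is a
simply connected nilpotent Lie group and $\Lambda\subset N\rtimes\Aut(N)$ is a
torsion-free discrete subgroup with finite image in $\Aut(N)$. The subgroup
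$\Lambda\cap N$ is a cocompact lattice in $N$, and it is characteristic in
$\Lambda$, see~\cite{LR}. Closed flat manifolds are examples. We need only the
following part of Fukaya's theorem \cite[Thm.~10.1]{Fuk88}; see also
\cite{CFG} and \cite[Thm.~2.1]{Roos}.

\begin{theorem}[Fukaya]\label{thm:fukaya}
Suppose that closed connected $n$-manifolds $M_i$ with uniformly bounded
sectional curvature converge to a compact metric space $X$. Then $X$ is
isometric to the orbit space of an $\Or(n)$-manifold $Y$ with a continuous
invariant Riemannian metric. For large $i$, there is an $\Or(n)$-equivariant
fiber bundle $\Fr(M_i)\to Y$ whose fibers are infranilmanifolds.
\end{theorem}

There is no loss in taking the action to be $C^\infty$ rather than $C^1$,
by~\cite{Palais}.

For a point $y$ of a Riemannian $G$-manifold $Y$, let
$\nu_y=T_yY/T_y(Gy)$ be the slice representation of $G_y$. The tangent cone of
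$Y/G$ at $[y]$ is $\nu_y/G_y$. Two invariant inner products on $\nu_y$ differ
by an equivariant linear automorphism, so the isometry class of this cone does
not depend on the invariant metric. By Lytchak and
Thorbergsson~\cite[Thm.~1.1]{LT}, if $\nu_y/G_y$ is isometric to a Riemannian
orbifold, then $\nu_y$ is polar. If this holds for all $y$, then the canonical
resolution of Lytchak~\cite[Thm.~1.1]{Lytchak} applies to the orbits of the
identity component of $G$. Being canonical, it is equivariant under all of
$G$. Together, these results give:

\begin{theorem}[Lytchak--Thorbergsson, Lytchak]\label{thm:resolution}
Let $Y$ be a Riemannian $G$-manifold such that each $\nu_y/G_y$ is isometric to
the quotient of a Euclidean space by a finite group. Then there are a
Riemannian $G$-manifold $\widehat Y$, all of whose orbits have the same
dimension, and a smooth equivariant map $\widehat Y\to Y$ that induces an
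isometry $\widehat Y/G\to Y/G$.
\end{theorem}

\section{Infranil bundles and torus bundles}\label{sec:bundles}

In this section, we show that an action which becomes free on an infranil
bundle is special, and that a special action becomes free on a torus bundle.

\subsection{The obstruction class of a nilpotent group}
Let $\Lambda$ be a group with center $Z$, and let $Q\subset\Out(\Lambda)$ be a
subgroup. Choose representatives $s(g)\in\Aut(\Lambda)$ of the elements
$g\in Q$, and elements $u(g,h)\in\Lambda$ with
$s(g)s(h)=\inn(u(g,h))\,s(gh)$. The formula
\begin{equation}\label{eq:c}
s(g)\big(u(h,k)\big)\,u(g,hk)=c(g,h,k)\,u(g,h)\,u(gh,k)
\end{equation}
defines a cocycle $c\colon Q^3\to Z$. Its class $\kappa_Q\in H^3(Q;Z)$, the
Eilenberg--MacLane obstruction, does not depend on the choices
\cite[Ch.~IV]{Brown}.

Any class of positive degree dies in a coinduced module, but that module is not
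finitely generated. We get around this by choosing the cocycle to be
polynomial, so that only finitely many dimensions of a regular representation
are needed, as in the cohomology theory of algebraic groups~\cite{Hochschild}.

\begin{lemma}\label{lem:efface}
Let $\Lambda$ be a finitely generated torsion-free nilpotent group with center
$Z$. There are a torsion-free subgroup $Q\subset\Out(\Lambda)$ of finite index,
a $Q$-module $L$ that is free abelian of finite rank, and a $Q$-equivariant
homomorphism $j\colon Z\to L$, such that $j_*\kappa_Q=0$ and $j$ is split
injective as a map of abelian groups.
\end{lemma}

\begin{proof}
All algebraic groups and morphisms below are defined over $\Q$. Let
$\mathbf N$ be the unipotent group whose rational points form the Malcev
completion of $\Lambda$, let $\mathfrak n$ be its rational Lie algebra, and let
$\mathbf Z$ be its center, so that $Z=\Lambda\cap\mathbf Z(\Q)$. The additive
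span $\mathfrak l$ of $\log\Lambda$ is a full lattice in $\mathfrak n$, and
$\exp(d\,\mathfrak l)\subset\Lambda$ for some integer $d\ge1$, see
\cite[Ch.~6]{Segal}. We regard $\mathbf A=\Aut(\mathbf N)=\Aut(\mathfrak n)$
as a matrix group by means of a basis of $\mathfrak l$. Then $\Aut(\Lambda)$
consists of integral matrices. Let $\mathbf I\cong\mathbf N/\mathbf Z$ be the
subgroup of inner automorphisms, and realize $\mathbf P=\mathbf A/\mathbf I$ as
a matrix group. The image of $a\in\mathbf A$ in $\mathbf P$ is denoted by
$\bar a$.

The projections $\mathbf A\to\mathbf P$ and $\mathbf N\to\mathbf I$ are torsors
under unipotent groups over affine varieties. Such torsors are trivial, because
the groups are iterated extensions of the additive group. So there are sections
\[
s\colon\mathbf P\to\mathbf A,\qquad t\colon\mathbf I\to\mathbf N,
\]
which are morphisms of varieties. After a translation, $s(1)=1$ and $t(1)=1$.
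Set $u(g,h)=t\big(s(g)s(h)s(gh)^{-1}\big)$. Then \eqref{eq:c} defines a
morphism $c\colon\mathbf P^3\to\mathbf Z$.

For a matrix group $\mathbf H$, let $\mathbf H(r)$ be its principal congruence
subgroup of level $r$. A regular function on $\mathbf H$ that vanishes at $1$
is a rational polynomial, without constant term, in the entries of $h-1$ and
$h^{-1}-1$. Clearing denominators gives the following fact.
\begin{itemize}
\item[$(*)$] A morphism of varieties $\mathbf H\to\mathbf N$ with $1\mapsto1$
maps $\mathbf H(r)$ into $\Lambda$ for all sufficiently divisible $r$.
Likewise, a morphism to another matrix group with $1\mapsto1$ maps
$\mathbf H(r)$ into any prescribed principal congruence subgroup.
\end{itemize}
Apply $(*)$ to the maps $a\mapsto\lambda^{-1}a^{\pm1}(\lambda)$, for $\lambda$
in a finite generating set of $\Lambda$. It follows that, for sufficiently
divisible $r$, the group $\mathbf A(r)$ is contained in $\Aut(\Lambda)$, where
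it has finite index. By $(*)$ again, there is $r_0\ge3$ such that the
torsion-free group $Q=\mathbf P(r_0)$ satisfies
\[
s(Q)\subset\Aut(\Lambda),\qquad u(Q\times Q)\subset\Lambda .
\]
Hence $g\mapsto[s(g)]$ is a homomorphism $Q\to\Out(\Lambda)$. It is injective,
since its composition with $\Out(\Lambda)\to\mathbf P(\Q)$ is the inclusion.
Its image has finite index: for sufficiently divisible $r$ and all
$a\in\mathbf A(r)$, we have $\bar a\in Q$ and
$t(a\,s(\bar a)^{-1})\in\Lambda$, so that $[a]=[s(\bar a)]$. We identify $Q$
with this image. By construction, $c|_{Q^3}$ represents $\kappa_Q$.

Write $Z$ additively, and let $Q$ act on functions $\varphi\colon Q\to Z$ by
$(g\varphi)(x)=\varphi(xg)$. For $z\in Z$ and $g,h\in Q$, define such functions
by
\[
j(z)(x)=xz,\qquad b(g,h)(x)=c(x,g,h).
\]
The map $j$ is equivariant, and evaluation at $x=1$ is a left inverse of it.
The cocycle identity for $c$ gives
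\[
\delta b(g,h,k)(x)=c(xg,h,k)-c(x,gh,k)+c(x,g,hk)-c(x,g,h)=x\,c(g,h,k),
\]
that is, $\delta b=j\circ c$.

It remains to find a finitely generated module containing all these functions.
Since $c$ is a morphism and $\mathbf P$ acts algebraically on $\mathbf Z$, the
functions $j(z)$ and $b(g,h)$ are restrictions to $Q$ of elements of a single
finite-dimensional subspace $U\subset\Q[\mathbf P]\otimes Z$. The regular
representation is locally finite, so we may enlarge $U$ to be invariant under
right translations. Let $L$ consist of the functions in $U|_Q$ that take values
in $Z$. It is a $Q$-module containing all $j(z)$ and $b(g,h)$. Evaluation at
suitable points $x_1,\dots,x_e\in Q$ is injective on the finite-dimensional
space $U|_Q$, and it embeds $L$ in $Z^e$. Thus $L$ is free abelian of finite
rank.
\end{proof}

\subsection{Characteristic classes of infranil fibrations}

\begin{proposition}\label{prop:detect}
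Let $M\to B$ be a fibration over a connected CW complex, whose fiber is an
infranilmanifold. There are a lattice $L$ on $B$ and a class
$\alpha\in H^2(B;L)$ detecting every map $BC\to B$ that does not lift to $M$.
\end{proposition}

\begin{proof}
Let $N/\Lambda$ be the fiber, and assume first that $\Lambda$ is nilpotent,
with center $Z$. The assertion is inherited by pullbacks, so it suffices to
prove it for the universal fibration with fiber $K(\Lambda,1)$,
see~\cite{May}. Its base $\cB$ has $\pi_1=\Out(\Lambda)$, $\pi_2=Z$, and no
other homotopy groups~\cite{Gottlieb}. More precisely, $\cB$ is the classifying
space of the crossed module $\Lambda\to\Aut(\Lambda)$, so its Postnikov
invariant is the class defined by \eqref{eq:c}, up to sign~\cite{MW}.

Take $Q$, $L$, and $j$ as in Lemma~\ref{lem:efface}, and let $\cB'\to\cB$ be
the finite covering with fundamental group $Q$. The Serre spectral sequence of
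$K(Z,2)\to\cB'\to BQ$ gives an exact sequence
\[
H^2(\cB';L)\longrightarrow\Hom_Q(Z,L)\longrightarrow H^3(Q;L),
\]
in which $j$ is sent to $\pm j_*\kappa_Q=0$. So there is
$\alpha'\in H^2(\cB';L)$ that restricts to $j$ on the universal covering
$K(Z,2)$.

Consider a map $f'\colon BC\to\cB'$. As $Q$ is torsion-free, $f'$ lifts to
$K(Z,2)$. This lift is a class $\zeta\in H^2(C;Z)$, and
$f'^*\alpha'=j_*\zeta$. Here $C$ acts trivially on the coefficients, so $j_*$
is injective because $j$ is split. Thus $\alpha'$ detects $f'$ unless $f'$ is
null-homotopic. By Lemma~\ref{lem:cover}, there is a class on $\cB$ that
detects every map $BC\to\cB$ which is not null-homotopic. Null-homotopic maps
lift to the total space, so the nilpotent case is proved.

In general, let $\Lambda_0=\Lambda\cap N$. As in any fibration, $\pi_1(M)$ acts
on the fundamental group $\Lambda$ of the fiber, in such a way that elements of
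$\Lambda$ act by conjugation. Hence it acts on the finite group
$H_1(\Lambda_0;\Z_3)$. Let $M'\to M$ be the finite covering given by the kernel
of this action. We claim that the elements of $\Lambda$ acting trivially are
exactly those of $\Lambda_0$. Indeed, such an element acts on
$H_1(\Lambda_0;\Z)/\text{torsion}$ with finite order and trivially modulo~$3$,
hence trivially. Its image in $\Aut(N)$ then acts trivially on $N/[N,N]$, so it
is unipotent. Having finite order, it is trivial.

Let $B'\to B$ be the finite covering given by the image of $\pi_1(M')$. By the
claim, $M'\to B'$ is a fibration with fiber $N/\Lambda_0$, and the nilpotent
case provides a class $\alpha'$ on $B'$. If $f\colon BC\to B$ does not lift to
$M$, then none of its lifts to $B'$ lifts further to $M'$. So either $f$ has no
lift to $B'$, or it has one that is detected by $\alpha'$. Now apply
Lemma~\ref{lem:cover}.
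\end{proof}

\subsection{Free actions on torus bundles}
A lattice $L$ on a manifold $Y$ defines a flat bundle of compact abelian groups
$\cT=L_\R/L$, where $L_\R=L\otimes\R$. A \emph{$\cT$-torsor} is a smooth bundle
$E\to Y$ with a smooth fiberwise simply transitive action of $\cT$. Since the
sheaf of smooth sections of $L_\R$ is fine, the sequence
$0\to L\to L_\R\to\cT\to0$ shows that $\cT$-torsors are classified by
$H^2(Y;L)$. The class vanishes if and only if there is a section.

A \emph{connection} on $E$ is a horizontal distribution that is invariant under
translation by locally constant sections of $\cT$. As for principal torus
bundles, connections form a nonempty affine space over $\Omega^1(Y;L_\R)$, the
curvature is a closed form in $\Omega^2(Y;L_\R)$, and adding $\eta$ to a
connection adds $d\eta$ to its curvature. A torsor over a $G$-manifold is
\emph{equivariant} if $G$ acts compatibly on $L$ and on $E$.

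For constant coefficients, the implication (i)$\Rightarrow$(ii) below follows
from the classification of equivariant torus bundles by Lashof, May, and
Segal~\cite{LMS}; see Haefliger and Salem~\cite{HS} for the case of orbifolds.

\begin{proposition}\label{prop:equiv}
For a $G$-manifold $Y$, the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $Y$ is special;
\item there is an equivariant torsor $E\to Y$ such that $G$ acts freely on $E$;
\item there is a $G$-equivariant fiber bundle $E\to Y$ with infranilmanifold
fibers such that $G$ acts freely on $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Clearly (ii) implies (iii). Assume (iii), and consider the bundle $E_G\to Y_G$.
Its pullback along $\iota_{y,C}$ is $(E_y)_C\to BC$, whose total space is
homotopy equivalent to the manifold $E_y/C$. As $BC$ has cohomology in
infinitely many degrees, this pullback has no section. So no $\iota_{y,C}$
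lifts to $E_G$, and Proposition~\ref{prop:detect} gives (i).

Now let $\alpha\in H^2(Y_G;L)$ be special. Embed $G$ in some $\Or(k)$, and let
$V$ be the Stiefel manifold of orthonormal $k$-frames in $\R^{k+3}$. It is a
closed $2$-connected manifold with a free isometric $G$-action. An equivariant
map $V\to EG$ induces a map $(V\times Y)/G\to Y_G$. Represent the pullback of
$\alpha$ by a torsor over the manifold $(V\times Y)/G$, and choose a connection
on it. Pulling back further, we get an equivariant torsor
$\widetilde E\to V\times Y$ with an invariant connection. Since $V$ is simply
connected, its lattice comes from an equivariant lattice on $Y$, which we also
call $L$.

We descend $\widetilde E$ to $Y$ as follows. The curvature along
$V\times\{y\}$ is a closed $2$-form $\Omega_y$ on $V$ with values in
$L_y\otimes\R$. As $H^2(V;\R)=0$, the form $\eta_y=d^*\Delta^{-1}\Omega_y$
satisfies $d\eta_y=\Omega_y$. It depends smoothly and equivariantly on $y$.
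Subtracting $\eta$ from the connection, we obtain an invariant connection that
is flat along each $V\times\{y\}$. Let $E_y$ be the set of parallel sections of
$\widetilde E$ over $V\times\{y\}$. Since $V$ is simply connected, evaluation
at any point $v\in V$ identifies $E=\bigcup_yE_y$ with
$\widetilde E|_{\{v\}\times Y}$, and the resulting smooth structure does not
depend on $v$. Thus $E\to Y$ is an equivariant torsor.

If $G$ does not act freely on $E$, then some subgroup $C\subset G_y$ of prime
order fixes a point of $E_y$. This point is a $C$-invariant section over
$V\times\{y\}$, so $\iota_{y,C}^*\alpha$ pulls back to zero under $V/C\to BC$.
The homotopy fiber $V$ of this map is $2$-connected, so the map is injective on
$H^2$ with any local coefficients. Hence $\iota_{y,C}^*\alpha=0$, a
contradiction.
\end{proof}

\section{Sequences of manifolds with bounded curvature}\label{sec:sequences}

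In this section, we prove Theorems~\ref{thm:A} and~\ref{thm:B}.

\subsection{Orbit spaces}
The collapse below is of the type constructed by Cheeger and
Gromov~\cite{CG}. As with lens spaces, we obtain it by dividing by finite
groups of translations, so no curvature estimate is needed. Doubling the
lattice provides such groups that are invariant under the monodromy and keep
the action free.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
(a) Let $Y$ be a special Riemannian $G$-manifold. By
Proposition~\ref{prop:equiv}, there is an equivariant $\cT$-torsor $E\to Y$ on
which $G$ acts freely, where $\cT=L_\R/L$. Then $E'=E\times_Y\cT$ is an
equivariant $(\cT\oplus\cT)$-torsor. By averaging, choose an invariant
connection on $E'$ and an invariant fiber metric on $L_\R$. Give $E'$ the
metric for which horizontal and vertical spaces are orthogonal, the projection
to $Y$ is a Riemannian submersion, and the vertical space is the orthogonal sum
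$L_\R\oplus L_\R$. The group $G$ acts freely and isometrically on $E'$, and
translations by locally constant sections are local isometries. Let $D$ be an
upper bound for the diameters of the fibers.

For a positive integer $a$, let $K_a$ be the kernel of the endomorphism
\begin{equation}\label{eq:isogeny}
\cT\oplus\cT\longrightarrow\cT\oplus\cT,\qquad
(\sigma,\tau)\longmapsto(\sigma-a\tau,\;a\sigma+\tau).
\end{equation}
It is a $G$-invariant bundle of finite groups, whose local sections are locally
constant. Hence the fiberwise quotient $E_a=E'/K_a$ inherits a $G$-invariant
metric, for which $E'\to E_a$ is a finite Riemannian covering and $E_a\to Y$ is
a Riemannian submersion. On each fiber, the differential of \eqref{eq:isogeny}
multiplies lengths by $\sqrt{1+a^2}$. So the fibers of $E_a\to Y$ have diameter
at most $D/\sqrt{1+a^2}$.

The equivariant map $E'\to E$, $(e,\tau)\mapsto e-a\tau$, is constant on the
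orbits of $K_a$. It descends to an equivariant map $E_a\to E$, and therefore
$G$ acts freely on $E_a$. Thus $M_a=E_a/G$ is a closed connected Riemannian
manifold. It has the fixed manifold $E'/G$ as a finite Riemannian covering, so
its curvature is bounded independently of $a$. The map $M_a\to Y/G$ is a
submetry whose fibers have diameter at most $D/\sqrt{1+a^2}$. Hence $M_a$
converges to $Y/G$ as $a\to\infty$.

(b) The $\Or(n)$-action on $\Fr(M_i)$ is free, so the $\Or(n)$-manifold $Y$ in
Theorem~\ref{thm:fukaya} is special by Proposition~\ref{prop:equiv}. A
continuous invariant metric is a uniform limit of smooth invariant metrics,
which gives the last assertion.
\end{proof}

\subsection{Orbifolds}
If an orbifold is a limit space, the manifold $Y$ in Theorem~\ref{thm:fukaya}
may be quite different from its frame bundle. The principal isotropy group may
be nontrivial, and a mirror may come from the fixed points of a circle, as in
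$\C/S^1=\R/\Z_2$. We remove these discrepancies by resolving the action and
applying Proposition~\ref{prop:equiv} a second time.

\begin{proposition}\label{prop:regular}
Let $Y$ be a special Riemannian $G$-manifold, all of whose orbits have the same
dimension. Then $Y/G$ is a special Riemannian orbifold.
\end{proposition}

\begin{proof}
Near an orbit, $Y$ has the form $G\times_HS$, where $H=G_y$ and $S$ is a slice.
Let $K$ be the kernel of the $H$-action on $S$. As all orbits have the same
dimension, $H/K$ is finite. The slices, with the metrics induced from the
normal spaces to the orbits and the actions of the groups $H/K$, are the charts
of a Riemannian orbifold $\cO=Y/G$. Let $m$ be its dimension.

Let $F\to Y$ be the principal $\Or(m)$-bundle of orthonormal frames normal to
the orbits. Locally $F=G\times_H\Fr(S)$, so $F/G=\Fr(\cO)$. Choose an
equivariant torsor $E\to Y$ with free $G$-action, and consider $F\times_YE$.
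The group $G\times\Or(m)$ acts freely on it, since $G$ acts freely on $E$, and
$\Or(m)$ acts only on the factor $F$, where it acts freely. Therefore
\begin{equation}\label{eq:flatbundle}
(F\times_YE)/G\longrightarrow F/G=\Fr(\cO)
\end{equation}
is an $\Or(m)$-equivariant map, and $\Or(m)$ acts freely on its domain. Locally
it is the map $(\Fr(S)\times_YE)/H\to\Fr(S)/H$, where $K$ acts trivially and
$H/K$ acts freely on $\Fr(S)$. So it is a proper submersion with fibers of the
form $E_y/K$.

The compact group $K$ acts freely and affinely on the torus $E_y$. Its identity
component $K^0$ acts trivially on the lattice, hence by translations. Thus
$E_y/K$ is the quotient of the torus $E_y/K^0$ by a free affine action of a
finite group, which is a closed flat manifold. By
Proposition~\ref{prop:equiv}, applied to \eqref{eq:flatbundle}, the orbifold
$\cO$ is special.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
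If $\cO$ is special, then it is a limit space by Theorem~\ref{thm:A}(a), applied
to $\Fr(\cO)$.

Conversely, let $\cO$ be a limit space. By Theorem~\ref{thm:A}(b), it is
isometric to $(Y,h)/G$, where $Y$ is a special $G$-manifold and $h$ is a
continuous invariant metric. Choose smooth invariant metrics $h_i$ converging
uniformly to $h$. The identity maps $\cO\to(Y,h_i)/G$ are bi-Lipschitz, with
constants tending to~$1$. For $x=[y]$, they induce pointed bi-Lipschitz maps,
with the same constants, from the tangent cone $\R^m/\Gamma_x$ of $\cO$ onto
$\nu_y/G_y$. The latter cone does not depend on $i$, so the two cones are
isometric by the Arzel\`a--Ascoli Theorem.

We can therefore apply Theorem~\ref{thm:resolution} to $(Y,h_1)$. A special
class pulls back to a special class under the equivariant map
$\widehat Y\to Y$. By Proposition~\ref{prop:regular}, $\cO'=\widehat Y/G$ is a
special orbifold. It is isometric to $(Y,h_1)/G$, so we have a homeomorphism
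$\cO\to\cO'$ under which corresponding points have isometric tangent cones. By
Lemma~\ref{lem:recognize}, $\cO$ is special.

Being special does not involve the metric, and the assertion on coverings is
Corollary~\ref{cor:cover}.
\end{proof}

\section{Examples}\label{sec:examples}

In this section, we apply Theorem~\ref{thm:B} to several families of orbifolds.

\subsection{Finite fundamental group}
Corollary~\ref{cor:C} should be compared with the fact that \emph{simply
connected} manifolds collapse along global torus actions, which underlies the
finiteness theorem of Petrunin and Tuschmann~\cite{PT}. Here nothing is assumed
about the topology of the approximating manifolds.

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By Theorem~\ref{thm:B}, we may assume that $\piorb(\cO)$ is trivial. Then all
lattices on $B\cO$ are constant. If $\cO$ is special, the proof of
Proposition~\ref{prop:equiv} gives a principal torus bundle $E\to\Fr(\cO)$ with
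a commuting free $\Or(m)$-action. The torus acts almost freely on the manifold
$E/\Or(m)$, with quotient $\cO$.

Conversely, let $\cO=M/T$, where the torus $T$ acts effectively and almost
freely. Then $B\cO\simeq M_T$. The pullback of the universal class in
$H^2(BT;\pi_1(T))$ restricts on an isotropy subgroup $C$ to the inclusion
$C\to T$, viewed as an element of $H^2(C;\pi_1(T))=\Hom(C,T)$. So it is
special.
\end{proof}

\begin{example}\label{ex:S7}
Let $\SU(2)$ act on the unit sphere $S^7\subset\C^4$ by its irreducible
representation. An element with eigenvalues $z^{\pm1}$ acts with eigenvalues
$z^{\pm1},z^{\pm3}$. So the isotropy groups are trivial or $\Z_3$, and the
latter occurs on a subset of dimension~$5$. The quotient $\cO$ is a singular
$4$-orbifold, with $\sec\ge1$ by O'Neill's formula. The fibration
$S^7\to B\cO\to B\SU(2)$ shows that $B\cO$ is $2$-connected. Thus
$H^2(B\cO;L)=0$ for all $L$, and $\cO$ is not a limit space for any metric.
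\end{example}

\subsection{Infinite monodromy}
One might hope to use only constant coefficients on finite coverings. The next
example shows that this would give a strictly smaller class of orbifolds.

\begin{example}
Let $\cO_0=S^7/S^1$ be the weighted projective space with weights $(1,1,1,3)$.
It has a single singular point, with local group $\Z_3$. The space $B\cO_0$ is
simply connected, $\pi_2(B\cO_0)=\Z$, and a generator of $H^2(B\cO_0;\Z)$ is
nonzero on $B\Z_3$. The sum of the weights is even, so the regular part is
spin. For the connected sum $\cO_1=\cO_0\,\#\,(S^1\times S^5)$ at a regular
point, we have $\pi_1(B\cO_1)=\langle t\rangle\cong\Z$ and
$\pi_2(B\cO_1)=\Z[t^{\pm1}]$. By general position, the class $t^2-3t+1$ is
represented by an embedded $2$-sphere in the regular part, and its normal
bundle is trivial by the spin condition. Surgery on this sphere gives a closed
$6$-orbifold $\cO$ with
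\[
\pi_1(B\cO)=\Z,\qquad \pi_2(B\cO)=L:=\Z[t^{\pm1}]/(t^2-3t+1)\cong\Z^2.
\]
The map $B\Z_3\to B\cO$ lifts to the universal covering $\widetilde{B\cO}$. The
identity class in $H^2(\widetilde{B\cO};L)=\Hom(L,L)$ pulls back under a
suitable lift to $\pm1\in L/3L=H^2(\Z_3;L)$, which is nonzero. Since
$H^3(\Z;L)=0$, the identity class comes from $H^2(B\cO;L)$. Hence $\cO$ is a
limit space.

On the other hand, no eigenvalue of $t$ on $L$ is a root of unity. If $L'$ is a
lattice with finite monodromy, then every equivariant homomorphism $L\to L'$ is
zero. So every class in $H^2(B\cO;L')$ vanishes on $\widetilde{B\cO}$, and none
is special.
\end{example}

\subsection{Undecidability}
Let $H$ be a finitely presented group, let $w$ be a word in its generators, and
let $A=A_5$ be the alternating group. Define the finitely presented group
\[
H_w=(H*A)\big/\big\langle\!\big\langle\,[a,wbw^{-1}]:a,b\in A\,
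\big\rangle\!\big\rangle .
\]
The following is the argument behind Gruenberg's theorem on the residual
finiteness of wreath products~\cite{Gruenberg}.

\begin{lemma}\label{lem:wreath}
If $w\ne1$ in $H$, then $A$ injects into $H_w$. If $w$ survives in a finite
quotient of $H$, then $A$ injects into a finite quotient of $H_w$. If $w$ dies
in all finite quotients of $H$, then $A$ dies in all finite quotients of $H_w$.
\end{lemma}

\begin{proof}
If $w$ survives in a quotient $\bar H$ of $H$, then the natural map from $H*A$
to the restricted wreath product $A\wr\bar H$ factors through $H_w$. This gives
the first two assertions. In any quotient of $H_w$ in which $w$ dies, the image
of $A$ is abelian, hence trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Let $A\subset\SO(3)\subset\SO(m+1)$ act on $S^m$. The orbifold $S^m/A$ has
fundamental group $A$, its local groups are subgroups of $A$, and $A$ itself is
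one of them. Take its connected sum, at a regular point, with a closed
orientable $m$-manifold with fundamental group $H$. The result has orbifold
fundamental group $H*A$. Its singular set has codimension $2$, so the relators
$[a,wbw^{-1}]$ are represented by disjoint embedded circles in the regular
part. Since $m\ge4$, surgery on these circles gives a closed orientable
orbifold $\cO_w$ with $\piorb(\cO_w)=H_w$ and with the same local groups.

If $w$ survives in a finite quotient of $H$, then $\cO_w$ is finitely covered
by a manifold, by Lemma~\ref{lem:wreath}, so it is special. Otherwise, it is
not special, by Lemmas~\ref{lem:wreath} and~\ref{lem:abelian}. By
Theorem~\ref{thm:B}, $\cO_w$ is a limit space if and only if $w$ survives in a
finite quotient of $H$.

By a theorem of Slobodskoi~\cite{Slobodskoi}, in the form stated in
\cite[Thm.~2.1]{BW}, there is a finitely presented group $H$ for which the set
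of words that survive in some finite quotient is not recursive. For this fixed
$H$, a surgery description of $\cO_w$ is computable from $w$, which proves the
first assertion. For the second, take a finitely presented group $H$ that is
not residually finite, and a word $w\ne1$ that dies in all its finite
quotients. Then $\cO_w$ is not a limit space, but it is good, because its local
groups inject into $H_w$.
\end{proof}

\section{Classification in dimensions at most three}\label{sec:low}

In this section, we prove Theorem~\ref{thm:D}. By Theorem~\ref{thm:B}, we must
decide which orbifolds are special.

A closed orbifold of dimension at most $2$ is finitely covered either by a
manifold or by a weighted projective line $S^3/S^1$, see
\cite[Ch.~13]{Thurston}. So it is a limit space, by Theorem~\ref{thm:B} and
Corollary~\ref{cor:C}. In dimension~$3$, the condition in Theorem~\ref{thm:D}
is necessary by Lemma~\ref{lem:abelian}, and it can fail:

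\begin{example}
Let $A_5\subset\SO(3)$ act on $S^3$. The singular set of $S^3/A_5$ is a theta
graph with edges labeled $2,3,5$. Let $S^2(5)$ be the teardrop, and form the
connected sum $\cO$ of $S^3/A_5$ and $S^2(5)\times S^1$ at points with local
group $\Z_5$. This group dies in $\piorb(S^2(5)\times S^1)$, and it normally
generates $A_5$. Hence the local group $A_5$ dies in $\piorb(\cO)$, and $\cO$
is not a limit space.
\end{example}

Now let $\cO$ be a closed $3$-orbifold whose universal covering has abelian
local groups. We show that it is special. By Corollary~\ref{cor:cover}, we may
pass to finite coverings, so we assume that $\cO$ is orientable. Its underlying
space is then a closed orientable $3$-manifold $N$, and its singular set
$\Sigma$ is a disjoint union of circles and trivalent graphs. Each circle or
edge $e$ has a label $n_e$ and a meridian $\mu_e$, and $\piorb(\cO)$ is the
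quotient of $\pi_1(N\smallsetminus\Sigma)$ by the relations $\mu_e^{n_e}=1$.

\subsection{Passing to a covering}

\begin{lemma}
There is a finite covering of $\cO$ whose local groups are abelian and have
trivial image in its orbifold fundamental group.
\end{lemma}

\begin{proof}
Replace each label $n_e$ by the order of $\mu_e$ in $\pi=\piorb(\cO)$, and
erase the edges and circles whose new label is $1$. The three meridians at a
vertex have product $1$, so if one of the new labels there is $1$, then the
other two agree. Otherwise, they still form a spherical triple. We thus obtain
an orbifold $\cO_0$ with fundamental group $\pi$. Every element of a local
group of $\cO_0$ is conjugate to a power of a meridian, so these groups inject
into $\pi$, and $\cO_0$ is good. By geometrization, good closed $3$-orbifolds
are finitely covered by manifolds, see~\cite{BLP,KL}. So $\pi$ has a normal
subgroup of finite index that meets the images of all local groups trivially.
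In the corresponding covering of $\cO$, the local groups are the kernels of the
maps $\Gamma_x\to\pi$, which are abelian by hypothesis.
\end{proof}

Replace $\cO$ by this covering. The only abelian vertex group is
$\Z_2\oplus\Z_2$, so all edges of the graph components of $\Sigma$ now have
label $2$.

\begin{lemma}\label{lem:inject}
For each graph component $\Sigma_0$ of $\Sigma$, the map
$H_1(\Sigma_0;\Z_2)\to H_1(N;\Z_2)$ is injective.
\end{lemma}

\begin{proof}
Suppose that a nonzero cycle $c$ in $\Sigma_0$ bounds modulo $2$ in $N$.
Intersection with a bounding chain is a homomorphism
$\pi_1(N\smallsetminus\Sigma)\to\Z_2$ that is nonzero on $\mu_e$ exactly when
$e$ belongs to $c$. These edges have label $2$, so the homomorphism factors
through $\piorb(\cO)$. This is impossible, as all meridians are trivial there.
\end{proof}

\subsection{Detecting the local groups}
Every subgroup of prime order in a vertex group is the group of an adjacent
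edge, and the homotopy class of $\iota_{y,C}$ is constant along each edge or
circle. It therefore suffices to find, for each of the finitely many edges and
circles, a class that detects the subgroups of prime order in its local group.

Let $\mathcal U$ be a closed regular neighborhood of a component of $\Sigma$,
and let $\chi\colon\piorb(\mathcal U)\to S^1$ be a character. It defines a flat
complex line orbibundle over $\mathcal U$. The restriction of this bundle to
the closed orientable surface $\partial\mathcal U$ has degree zero, so it is
trivial, and the bundle extends to $\cO$. The first Chern class of the
extension, in $H^2(B\cO;\Z)$, detects every subgroup of prime order in a local
group of $\mathcal U$ on which $\chi$ is nontrivial. There are three cases.

\begin{enumerate}[(a)]
\item For a circle with label $k$, we have $\piorb(\mathcal U)=\Z_k\times\Z$,
and we take $\chi$ injective on $\Z_k$.

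\item Suppose that the edge $e$ belongs to a cycle $c$ modulo $2$ in a graph
component $\Sigma_0$. The group $\piorb(\mathcal U)$ is the fundamental group
of a graph of groups over $\Sigma_0$, with vertex groups $\Z_2\oplus\Z_2$ and
edge groups $\Z_2$. An even number of edges at each vertex belong to $c$. So
there is a character equal to $-1$ on the meridians of the edges of $c$, and to
$1$ on the other meridians. It detects the group of $e$.

\item Otherwise, $e$ separates $\Sigma_0$. Each of the two sides contains an
embedded circle, since all its vertices have degree at least $2$. Choose loops
$\gamma_1$ and $\gamma_2$ in the two sides, based at the endpoints of $e$ and
freely homotopic within $\Sigma_0$ to these circles. By
Lemma~\ref{lem:inject}, their classes $a_1,a_2\in H_1(N;\Z_2)$ are linearly
independent. Let $\cO'\to\cO$ be induced by the unbranched covering of $N$ with
deck group $H_1(N;\Z_2)$. The commutator of $\gamma_1$ and $e\gamma_2e^{-1}$
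lifts to a closed path in the singular set of $\cO'$. This path runs once over
each of four distinct lifts of $e$, indexed by $a_1$, $a_1+a_2$, $a_2$, and
$0$. So a lift of $e$ belongs to a cycle modulo~$2$. By (b), its group is
detected on $B\cO'$, and by Lemma~\ref{lem:cover}, the group of $e$ is detected
on $B\cO$.
\end{enumerate}
Combining these classes gives a special class, and Theorem~\ref{thm:D} is
proved.\qed

\appendix
\section{Recognizing an orbifold from its tangent cones}\label{app}

Here we supply the last step in the proof of Theorem~\ref{thm:B}.

\begin{lemma}\label{lem:recognize}
Let $\phi\colon\cO\to\cO'$ be a homeomorphism between the underlying spaces of
closed Riemannian $m$-orbifolds, such that the tangent cones at $x$ and
$\phi(x)$ are isometric for all $x$. Then $\phi$ is an isomorphism of
topological orbifolds. In particular, $\cO$ is special if and only if $\cO'$
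is.
\end{lemma}

\begin{proof}
We begin with a uniqueness statement. Let $\widetilde U$ be a chart with group
$\Gamma$, let $W\subset\widetilde U$ be open and connected, and let
$\psi\colon W\to\widetilde U$ be a local homeomorphism covering the identity.
We claim that $\psi$ is the restriction of an element of $\Gamma$. This is
clear on each component of the regular part of $W$. The elements on the two
sides of a mirror agree on the mirror, so they are equal or differ by the
reflection in it. The second possibility contradicts local injectivity. Since
strata of codimension at least $2$ do not disconnect $W$, the claim follows.

Next we show that $\phi$ lifts, near each point $x$, to a homeomorphism between
open subsets of charts. The largest Euclidean factor of $\R^m/\Gamma_x$ has the
dimension of the stratum of $x$, so $\phi$ preserves the codimensions of
strata. In codimension at most $2$, the tangent cone also determines the local
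group, which is trivial, a reflection group of rank at most $2$, or a cyclic
group of rotations.

In the reflection case, the orbifold near $x$ is a chamber. The map $\phi$
matches the walls at $x$ with those at $\phi(x)$, and we extend it to the
charts by reflections. In the rotation case, let $U$ and $U'$ be small balls
about $x$ and $\phi(x)$, with $\phi(U)\subset U'$. Their regular parts have
infinite cyclic fundamental groups. The map between these groups induced by
$\phi$ is onto, since $\phi(U)$ contains a smaller ball about $\phi(x)$, so it
is an isomorphism. Thus $\phi$ lifts to an open embedding of the cyclic
coverings of degree $|\Gamma_x|$, and this lift extends over the axes.

For an arbitrary point $x$, take ball charts $\widetilde U\to U$ and
$\widetilde U'\to U'$ centered over $x$ and $\phi(x)$, with
$\phi(U)\subset U'$. Let $S\subset\widetilde U$ be the preimage of the strata
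of codimension at least $3$. By the previous paragraphs, the germs of local
homeomorphisms into $\widetilde U'$ that lift $\phi$ form a covering space of
$\widetilde U\smallsetminus S$. This set is connected and simply connected, so
there is a global lift
$\widetilde\phi\colon\widetilde U\smallsetminus S\to\widetilde U'$ that is a
local homeomorphism. It extends continuously to each $z\in S$. Indeed, the
complement of $S$ in a small ball about $z$ is connected, and it is mapped into
a union of small disjoint balls about the finitely many points over
$\phi([z])$, hence into one of them. In the same way, $\phi^{-1}$ has a lift
defined on a smaller chart. By the uniqueness statement, applied away from the
strata of codimension at least $3$, and by continuity, the two compositions of
these lifts agree near the centers with elements of the local groups. Hence
$\widetilde\phi$ is a homeomorphism near the center.

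By uniqueness again, these local lifts conjugate changes of charts of $\cO$ to
changes of charts of $\cO'$. So the two groupoids of germs are equivalent as
topological groupoids. This gives a homotopy equivalence $B\cO\simeq B\cO'$
that is compatible with the maps from the classifying spaces of the local
groups~\cite{Haefliger}. It carries special classes to special classes.
\end{proof}

\end{document}
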